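\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ve}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\PV}{\operatorname{PV}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}
\allowdisplaybreaks

\title[Uniform curvature estimates for stable $s$-minimal surfaces]{Stable $s$-minimal surfaces satisfy curvature estimates \\ that are uniform as $s \downarrow 0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

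\begin{document}

\begin{abstract}
We prove that stable nonlocal minimal surfaces in $\bR^3$ satisfy an interior curvature estimate with a single constant for all $s\in(0,1)$, and that the same holds in $\bR^4$ for all small $s$. In every dimension $N\geq 4$, stable $s$-minimal hypersurfaces subconverge in $C^2$ as $s\downarrow 0$, with multiplicity one, outside a closed set of dimension at most $N-5$. No assumption is made on the exterior data.
\end{abstract}

\maketitle

\section{Introduction}

The fractional perimeter of Caffarelli, Roquejoffre, and Savin~\cite{CRS} depends on a parameter $s\in(0,1)$, and it degenerates at both ends of this interval. As $s\uparrow1$ it approaches the classical perimeter. There, estimates independent of $s$ were obtained by Caffarelli--Valdinoci~\cite{CV} for minimizers and by Chan--Dipierro--Serra--Valdinoci~\cite{CDSV} for stable surfaces. As $s\downarrow0$ the leading term of the energy is a volume, which does not see the interface, and the exterior datum enters the equation with weight $1/s$. We show that stable surfaces nevertheless keep their regularity in this limit.

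\begin{theorem}\label{thm:main}
There are universal constants $s_*>0$ and $C$ with the following property. Let $E\subset\bR^N$ be a stable $s$-minimal set in $B_1$, with $C^2$ boundary in $B_1$ and arbitrary outside $B_1$. Suppose that $N=3$ and $s\in(0,1)$, or that $N=4$ and $s\in(0,s_*)$. Then the second fundamental form of $\partial E$ satisfies
\[
\sup_{\partial E\cap B_{1/2}}|A|\leq C .
\]
\end{theorem}

For a fixed $s$, the regularity of stable surfaces reduces to the flatness of stable cones, through the area bounds of Cinti--Serra--Valdinoci~\cite{CSV} and the work of Cabr\'e--Cinti--Serra~\cite{CCS20,CCS25} and Caselli--Florit-Simon--Serra~\cite{CFS2}. Stable cones are flat in $\bR^N$, $3\le N\leq7$, when $s$ is close to $1$~\cite{CCS20,CDSV,DSTV}. In $\bR^3$ they are flat for small $s$ by Tsiamis~\cite{Tsi}, and for every $s$ by Thompson~\cite{Tho}. The reduction to cones gives constants that depend on $s$, and the estimates of~\cite{Tho} do not reach $\bR^4$.

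Tsiamis~\cite{Tsi} proved an area bound that is uniform as $s\downarrow0$, and deduced that the links of smooth stable cones converge in strict BV. We obtain smooth convergence, and we do not assume that the surfaces are cones.

\begin{theorem}\label{thm:compactness}
Let $N\geq4$, let $s_j\downarrow0$, and let $E_j$ be stable $s_j$-minimal sets with $C^2$ boundary in an open set $U\subset\bR^N$. After passing to a subsequence, $\one_{E_j}\to\one_E$ in $L^1_{\rm loc}(U)$, and $\partial E_j\cap U$ converges locally in the Hausdorff distance to $M=\spt|D\one_E|$. Moreover:
\begin{enumerate}[(i)]
\item The convergence is in $C^2$, with multiplicity one, outside a closed set $\operatorname{sing}M$. This set is empty if $N=4$, is discrete if $N=5$, and has Hausdorff dimension at most $N-5$ in general.
\item If $\one_{E_j}\to\one_E$ in $L^1_{\rm loc}(\bR^N)$, then the function
\[
x\mapsto\PV\int_{\bR^N}(\one_{E}-\one_{E^c})(y)\Bigl(\frac1{|x-y|^{N}}-\frac{\one_{\{|y|>1\}}}{|y|^{N}}\Bigr)dy
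\]
is constant on $M\setminus\operatorname{sing}M$.
\end{enumerate}
\end{theorem}

The proof includes a classification of the limit cones in four dimensions, which has the following consequences at fixed $s$.

\begin{corollary}\label{cor}
There is an $s_*>0$ such that the following hold for $s\in(0,s_*)$.
\begin{enumerate}[(i)]
\item Every entire stable $s$-minimal hypersurface of class $C^2$ in $\bR^4$ is a hyperplane.
\item Every stable $s$-minimal cone in $\bR^4$ with $C^2$ boundary away from the origin is a half-space.
\item Minimizers of the $s$-perimeter in $B_1\subset\bR^4$ are smooth and satisfy the estimate of Theorem~\ref{thm:main}.
\end{enumerate}
\end{corollary}

In the other direction, for small $s$ there are singular cones in $\bR^7$ that are stable~\cite{DDW} and even minimizing~\cite{Pal}. We do not determine the critical dimension. The cases $N=5,6$, and the case $N=4$ with intermediate $s$, are not settled here.

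\subsection{Strategy of the proof}
Blow-up arguments rest on density estimates, an $\ve$-regularity theorem, and a monotonicity formula. We need versions of all three that survive as $s\downarrow0$.

The first two come from the stability inequality. Far away parts of $E$ enter this inequality through $\nabla|z|^{-N-s}$, which is integrable at infinity even for $s=0$. Two De Giorgi iterations then give a lower density bound (Lemma~\ref{lem:density}) and show that an almost flat stable surface is a graph (Proposition~\ref{prop:eps}). Bellettini~\cite{Bel} used such an iteration for classical stable hypersurfaces.

The monotone quantity of~\cite{CRS} becomes constant to leading order as $s\downarrow0$. We show that the exterior datum must be balanced up to an error $O(s)$ (Lemma~\ref{lem:tail}). As a result, the monotone quantity equals a fixed constant up to an error $O(s^2)$, which is exactly the size of its derivative (Proposition~\ref{prop:mono}). Hence blow-ups of the limit are cones, and their links enclose half of the sphere.

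These links are classified in Section~\ref{sec:links}. We use the test function $1-a\cdot\nu$ of~\cite{Tsi}, and comparison with an equator as in~\cite{Tho}. Two further steps give dimension four. We split the Hardy kernel at its value on orthogonal pairs, and we bound the remaining kernel from below by tangent lines. The resulting error involves only the second spherical harmonic of the phase, which is controlled by Crofton's formula at the angle $\pi/3$.

\subsection{Connections to other problems}
Theorem~\ref{thm:compactness}(ii) is the equation of constant curvature for the $0$-perimeter of De Luca--Novaga--Ponsiglione~\cite{DNP}. The variational asymptotics of minimizers as $s\downarrow0$ are studied in~\cite{DPPP}. Bucur--Lombardini--Valdinoci~\cite{BLV} showed that, for small $s$, unbalanced exterior data force minimizers either to be trivial or to have dense boundary. Lemma~\ref{lem:tail} is a quantitative interior statement of this kind for stable sets.

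\section{Preliminaries}

Fix $N\geq3$ and $\bar s\in(0,1)$. Unless stated otherwise, $s\in(0,\bar s]$, and the constants $c,C>0$ depend only on $N$ and $\bar s$. We write $K(z)=|z|^{-N-s}$, and abbreviate $K(x-y)$ to $K$ in integrals. For a set $E$ we put $u=\one_E-\one_{E^c}$, and we denote by $\mu=|D\one_E|$ the perimeter measure and by $\nu$ the outer normal.

For an open set $U$, we write $E\in\cS_s(U)$ if:
\begin{itemize}
\item $M=\partial E\cap U$ is a $C^2$ hypersurface bounding $E$;
\item $\PV\int u(y)K(x-y)\,dy=0$ for every $x\in M$;
\item the second variation of the $s$-perimeter is non-negative for vector fields compactly supported in $U$.
\end{itemize}
Such an $M$ is smooth~\cite{BFV}. The uniform area bound of~\cite[Lemma 3.2 and Proposition 3.4]{Tsi} states that
\begin{equation}\label{area}
\mu(B_r(x))\leq Cr^{N-1}\qquad\text{whenever } E\in\cS_s(B_{8r}(x)).
\end{equation}

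\subsection{The localized stability inequality}
Let $R\geq2$ and $E\in\cS_s(B_{100R})$. Choose $\chi\in C_c^\infty(B_{3R};[0,1])$ with $\chi=1$ on $B_{2R}$ and $|\nabla\chi|\leq2/R$, and put $\sigma=\chi\mu$. Summing~\eqref{area} over dyadic annuli gives, for $x\in B_{3R}$ and $\delta>0$,
\begin{equation}\label{potential}
\int_{B_\delta(x)}|x-y|^2K\,d\sigma_y\leq C\delta^{1-s},\qquad\int_{B_\delta(x)^c}K\,d\sigma_y\leq C\delta^{-1-s}.
\end{equation}
For $x\in M\cap B_R$ we define
\begin{gather*}
\tau(x)=\int_E\nabla_y\bigl[(1-\chi(y))K(x-y)\bigr]dy,\qquad p(x)=\int K\,(1-\nu_x\cdot\nu_y)\,d\sigma_y,\\
q=p-\nu\cdot\tau,\qquad Jh(x)=\PV\int K\,(h_y-h_x)\,d\sigma_y+q(x)h_x .
\end{gather*}
Note that $|\tau|\leq C/R$, uniformly in $s$. If $\partial E$ is smooth everywhere, then $\tau=\int(1-\chi)K\nu\,d\mu$. In general, $E$ outside $B_{50R}$ contributes a smooth potential to the equation. The second variation formula (see~\cite[Theorem 6.1]{FFMMM} and~\cite[Proposition 3.1]{CDSV}) and the tangential derivative of the equation read
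\begin{equation}\label{stab}
\int q\,\phi^2\,d\mu\leq\frac12\iint K\,(\phi_x-\phi_y)^2\,d\sigma\,d\sigma,\qquad\qquad J\nu=-\tau ,
\end{equation}
for every Lipschitz function $\phi$ supported in $B_R$.

\begin{lemma}\label{lem:tests}
Let $\eta$ be Lipschitz and supported in $B_R$. If $|a|\leq1$ and $f=1-a\cdot\nu$, then
\begin{equation}\label{test1}
\int\eta^2p\,d\mu\leq\frac12\iint K\Bigl[(\eta_x-\eta_y)^2f_xf_y+(\eta_x^2-\eta_y^2)\,a\cdot(\nu_x-\nu_y)\Bigr]d\sigma\,d\sigma+\frac CR\int\eta^2d\mu .
\end{equation}
If $\lambda\in[0,1]$ and $h=\nu_N-\lambda$, then
\begin{equation}\label{test2}
\iint K\,\eta_x^2\,h_-(x)h_+(y)\,d\sigma\,d\sigma\leq\frac12\iint K\,(\eta_x-\eta_y)^2h_-(x)h_-(y)\,d\sigma\,d\sigma+\frac CR\int\eta^2h_-\,d\mu .
\end{equation}
\end{lemma}
\begin{proof}
Let $Q(g,\phi)=\frac12\iint K(g_x-g_y)(\phi_x-\phi_y)\,d\sigma\,d\sigma-\int qg\phi\,d\mu$, which equals $-\int\phi\,Jg\,d\mu$ for smooth $g$. Since
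\[
(\eta_xg_x-\eta_yg_y)^2=(\eta_x-\eta_y)^2g_xg_y+(g_x-g_y)(\eta_x^2g_x-\eta_y^2g_y),
\]
the inequality~\eqref{stab} with $\phi=\eta g$ becomes
\begin{equation}\label{product}
-Q(g,\eta^2g)\leq\frac12\iint K\,(\eta_x-\eta_y)^2g_xg_y\,d\sigma\,d\sigma .
\end{equation}
For $g=f$ we have $Jf=q+a\cdot\tau$, so the left side is $\int\eta^2(q-q\,a\cdot\nu+f\,a\cdot\tau)\,d\mu$. Testing $J\nu=-\tau$ with $\eta^2a$ gives
\[
\int\eta^2q\,a\cdot\nu\,d\mu=\frac12\iint K\,(\eta_x^2-\eta_y^2)\,a\cdot(\nu_x-\nu_y)\,d\sigma\,d\sigma-\int\eta^2a\cdot\tau\,d\mu ,
\]
and~\eqref{test1} follows. For $g=h_-=h_+-h$, the left side of~\eqref{product} is
\[
\iint K\,\eta_x^2h_-(x)h_+(y)\,d\sigma\,d\sigma-\int\eta^2h_-\,Jh\,d\mu .
\]
Since $p\geq0$, we have $Jh=-\tau_N-\lambda q\leq2|\tau|$. This proves~\eqref{test2}.
\end{proof}

Take $R=2$ and $a=0$. If $0\leq\eta\leq1$ has Lipschitz constant at most $1/d$ with $d\le1$, then~\eqref{test1} and~\eqref{potential} give
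\begin{equation}\label{cacc}
\int\eta^2p\,d\mu\leq Cd^{-2}\mu(\spt\eta).
\end{equation}
By~\eqref{area} and scaling, it follows that
\begin{equation}\label{energy}
\iint_{B_r(x_0)\times B_r(x_0)}K\,(1-\nu_x\cdot\nu_y)\,d\mu\,d\mu\leq Cr^{N-2-s}\qquad\text{whenever }E\in\cS_s(B_{200r}(x_0)).
\end{equation}
We will also use the usual iteration lemma: if $0\le a_{k+1}\leq\Lambda^{k+1}a_k^{N/(N-1)}$ and $a_0$ is small in terms of $\Lambda$ and $N$, then $a_k\to0$.

\section{Compactness of stable $s$-minimal surfaces for $s\sim0$}

We first show that a stable surface cannot have small area.

\begin{lemma}\label{lem:density}
If $E\in\cS_s(B_{200r}(x))$ and $x\in M$, then $\mu(B_r(x))\geq c_1r^{N-1}$, where $c_1=c_1(N,\bar s)>0$.
\end{lemma}
\begin{proof}
We may assume that the ball is $B_1$. Let $m(r)=\mu(B_r)$, let $\frac12\leq r<r'\leq1$, and put $d=r'-r$. We claim that
\begin{equation}\label{iter1}
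m(r)\leq Cd^{-2}m(r')^{\frac N{N-1}} .
\end{equation}
Let $\theta>0$ be a small dimensional constant. The claim is immediate if $m(r')\geq\theta d^{N-1}$, so assume the opposite and fix $x\in M\cap B_r$. Since $M$ has density one at $x$, there is a radius $\delta=2^{-k}d$, $k\geq1$, with
\[
\mu(B_\delta(x))\geq\theta\delta^{N-1},\qquad\mu(B_{2\delta}(x))<\theta(2\delta)^{N-1}.
\]
Let $\zeta$ be a cutoff between these two balls. Since $\int\zeta\nu\,d\mu=\int_E\nabla\zeta=-\int_{E^c}\nabla\zeta$, the relative isoperimetric inequality gives, for $\theta$ small,
\[
\Bigl|\int\zeta\nu\,d\mu\Bigr|\leq C\delta^{-1}\mu(B_{2\delta}(x))^{\frac N{N-1}}\leq\tfrac12\theta\delta^{N-1}.
\]
Therefore
\[
p(x)\geq(2\delta)^{-N}\int\zeta\,(1-\nu_x\cdot\nu)\,d\mu\geq\frac c\delta\geq c\,m(r')^{-\frac1{N-1}}.
\]
Inserting this in~\eqref{cacc}, with $\eta$ a cutoff between $B_r$ and $B_{r'}$, proves~\eqref{iter1}. If $m(1)$ were small, the iteration lemma for $a_k=m(\frac12+2^{-k-1})$ would give $m(\frac12)=0$. This is impossible, since $0\in M$.
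\end{proof}

The next result extends the strict convergence in~\cite[Theorem 3.5]{Tsi} from cones to general surfaces.

\begin{proposition}\label{prop:limit}
Let $s_j\to s\in[0,\bar s]$ and $E_j\in\cS_{s_j}(U_j)$, where each compact subset of the open set $U$ lies in $U_j$ for large $j$. Along a subsequence, the following hold in $U$.
\begin{enumerate}[(i)]
\item $\one_{E_j}\to\one_E$ in $L^1_{\rm loc}$, and $(x,\nu_j)_\#\mu_j\rightharpoonup(x,\nu)_\#\mu$.
\item $M_j\to M:=\spt\mu$ locally in the Hausdorff distance.
\item $E$ satisfies the bounds~\eqref{area} and~\eqref{energy} with the limit exponent $s$.
\end{enumerate}
\end{proposition}
\begin{proof}
By~\eqref{area}, we may assume that $\one_{E_j}\to\one_E$ and $\mu_j\rightharpoonup\tilde\mu$. Let $\rho_\delta$ be a standard mollifier, and put $\alpha=\rho_\delta*\mu_j$ and $\beta=|\rho_\delta*D\one_{E_j}|\le\alpha$. For a small ball $B$ and $\delta$ below its radius $r$,
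\[
\int_B(\alpha-\beta)^2\leq\int_B(\alpha^2-\beta^2)\leq C\delta^{-N}\iint_{(2B\times2B)\cap\{|x-y|<2\delta\}}(1-\nu_x\cdot\nu_y)\,d\mu_j\,d\mu_j .
\]
We integrate against $d\delta/\delta$, use~\eqref{energy}, and apply Fatou's lemma to obtain
\[
\int_0^{r}\bigl\|\rho_\delta*\tilde\mu-|\rho_\delta*D\one_E|\bigr\|^2_{L^2(B)}\frac{d\delta}\delta<\infty .
\]
The norm therefore tends to zero along some sequence $\delta\downarrow0$. The two functions inside it converge weakly to $\tilde\mu$ and $|D\one_E|$, so $\tilde\mu=\mu$. Reshetnyak's continuity theorem now gives (i). Part (ii) follows from Lemma~\ref{lem:density}, and (iii) from lower semicontinuity.
\end{proof}

We can now prove the uniform $\ve$-regularity theorem.

\begin{proposition}\label{prop:eps}
There is an $\ve_0=\ve_0(N,\bar s)>0$ with the following property. Suppose that $E\in\cS_s(B_{1000})$ and $|(E\triangle\{x_N<0\})\cap B_{1000}|\leq\ve_0$. Then $M\cap(B'_{1/8}\times(-\frac14,\frac14))$ is the graph of a function $\varphi$ on $B'_{1/8}\subset\bR^{N-1}$ with $\|\varphi\|_{C^{2,1/2}}\leq C$.
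\end{proposition}
\begin{proof}
\step{Step 1: The normal is almost constant.}
Fix $\kappa\in(0,1)$. We show that $\nu_N\geq1-\kappa$ on $M\cap B_{1/2}$ if $\ve_0$ is small in terms of $\kappa$. Set
\[
d_k=2^{-k-2},\quad r_k=\tfrac12+2d_k,\quad\lambda_k=1-\kappa+2\kappa d_k,\quad a_k=\mu\bigl(B_{r_k}\cap\{\nu_N<\lambda_k\}\bigr).
\]
By Proposition~\ref{prop:limit}(i) and a compactness argument, $a_0\to0$ as $\ve_0\to0$. By the iteration lemma, it suffices to prove
\begin{equation}\label{iter2}
a_{k+1}\leq C\kappa^{-2}d_k^{-4}a_k^{\frac N{N-1}} .
\end{equation}
Assume that $a_k>0$, and define $\delta$ by $c_1\delta^{N-1}=2a_k$. If $\delta\geq d_k$, then~\eqref{iter2} follows from $a_{k+1}\leq a_k$.

If $\delta<d_k$, let $h=\nu_N-\frac12(\lambda_k+\lambda_{k+1})$. For $x\in M\cap B_{r_{k+1}}$, Lemma~\ref{lem:density} shows that $B_\delta(x)\cap\{\nu_N\geq\lambda_k\}$ has measure at least $a_k$. Hence
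\[
\int K\,h_+(y)\,d\sigma_y\geq\tfrac12\kappa d_k\,\delta^{-N}a_k .
\]
Also, $h_-\geq\frac12\kappa d_k$ on $\{\nu_N<\lambda_{k+1}\}$. We apply~\eqref{test2} with $R=2$ and a cutoff $\eta$ between $B_{r_{k+1}}$ and $B_{r_k}$. By~\eqref{potential}, its right side is at most $Cd_k^{-2}a_k$. Thus $\frac14\kappa^2d_k^2\delta^{-N}a_ka_{k+1}\leq Cd_k^{-2}a_k$, which is~\eqref{iter2}.

\step{Step 2: Conclusion.}
By Step 1, $\one_E$ is non-increasing in $x_N$ inside $B_{1/2}$. By Proposition~\ref{prop:limit}(ii), $M\cap B_{1/2}$ is Hausdorff close to the horizontal disk. Therefore $M\cap(B'_{1/4}\times(-\frac14,\frac14))$ is a single graph with slope at most $C\sqrt\kappa$. For $\kappa$ small, Lemma~\ref{lem:schauder} applies after rescaling.
\end{proof}

The exterior term in the equation is of size $1/s$ for a general set. We show next that it is bounded whenever an interface is present.

\begin{lemma}\label{lem:tail}
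If $E\in\cS_s(B_{2r})$ and $0\in M$, then
\[
\Bigl|\int_{|y|>r}\frac{u(y)}{|y|^{N+s}}\,dy\Bigr|\leq Cr^{-s}.
\]
\end{lemma}
\begin{proof}
Take $r=1$, and suppose that these integrals $T_j$ diverge along a sequence $E_j$. Let $E$ be a limit as in Proposition~\ref{prop:limit}. Since $0\in\spt\mu$, the set $E$ has a reduced boundary point in $B_{1/4}$, and it is close to a half-space at small scales around that point. Proposition~\ref{prop:eps} gives $\rho>0$ and points $x_j\in M_j\cap B_{1/2}$ such that $M_j\cap B_\rho(x_j)$ is a graph with uniformly bounded $C^2$ norm.

The contribution of $B_\rho(x_j)$ to the equation at $x_j$ is then bounded, and hence so is the contribution of its complement. The latter differs from $T_j$ by a bounded amount, because $|K(x_j-y)-K(y)|\leq C|y|^{-N-1}$ for $|y|>1$. This is a contradiction.
\end{proof}

Write $X=(x,t)\in\bR^{N+1}_+$, and let $v=P_t*u$ be the Caffarelli--Silvestre extension~\cite{CS}, where
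\[
P_t(x)=\frac{c_{N,s}\,t^s}{(|x|^2+t^2)^{\frac{N+s}2}},\qquad c_{N,s}=\frac{\Gamma(\frac{N+s}2)}{\pi^{N/2}\,\Gamma(\frac s2)}\asymp s .
\]
It solves $\dv(t^{1-s}\nabla v)=0$. Put $\Theta(r)=r^{s-N}\int_{B_r^+}t^{1-s}|\nabla v|^2$. If $E$ is stationary in $B_R$, the monotonicity formula~\cite{CRS,MSW,CFS1} states that, for $0<r_1<r_2<R$,
\begin{equation}\label{mono}
\Theta(r_2)-\Theta(r_1)=2\int_{B_{r_2}^+\setminus B_{r_1}^+}t^{1-s}|X|^{s-N-2}(X\cdot\nabla v)^2\,dX .
\end{equation}

\begin{proposition}\label{prop:mono}
If $E\in\cS_s(B_{100})$ and $0\in M$, then $Z=s^{-1}X\cdot\nabla v$ satisfies
\[
\int_{B_1^+}t^{1-s}|X|^{s-N-2}Z^2\,dX\leq C .
\]
\end{proposition}
\begin{proof}
Let $\zeta$ be smooth and non-increasing, with $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,\infty)$. Define
\[
\tilde\Theta(r)=r^{s-N}\int\zeta(|X|/r)\,t^{1-s}|\nabla v|^2=\int_1^2|\zeta'(\rho)|\,\rho^{N-s}\,\Theta(\rho r)\,d\rho .
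\]
For $r\leq\frac12$, monotonicity gives $\Theta(1)-\Theta(2r)\leq\tilde\Theta(1)-\tilde\Theta(r)$. By~\eqref{mono}, it suffices to prove that
\begin{equation}\label{expansion}
\tilde\Theta(r)=c_{N,s}|\bS^{N-1}|\int_{\bR^N}\zeta(|x|)\,dx+O(s^2)\qquad\text{for }0<r\leq1 .
\end{equation}
By scaling, we may take $r=1$. For a.e.\ $x$, the function $t^{1-s}\partial_tv$ tends to $s\,c_{N,s}\int(u_y-u_x)K\,dy$ as $t\downarrow0$. It is dominated by $C\int|u_y-u_x|K\,dy$, which is locally integrable. Integrating by parts twice, we find
\[
\tilde\Theta(1)=s\,c_{N,s}\int\zeta(|x|)\int(1-u_xu_y)K\,dy\,dx+\frac12\int v^2\,\dv\bigl(t^{1-s}\nabla[\zeta(|X|)]\bigr)dX .
\]

In the first double integral, the region $|x-y|<1$ contributes at most $C\mu(B_3)\leq C$. For $|x|\leq2$, Lemma~\ref{lem:tail} gives
\[
\int_{|x-y|>1}(1-u_xu_y)K\,dy=\frac{|\bS^{N-1}|}s+O(1).
\]
Since $c_{N,s}\asymp s$, the first term equals the right side of~\eqref{expansion}.

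For the second term, let $|X|\leq2$ and split the integral defining $v$ at $|y|=4$. The inner part is at most $Cs(1+|\log t|)$, and the outer part is $O(s)$ by Lemma~\ref{lem:tail}. Since $|\dv(t^{1-s}\nabla[\zeta(|X|)])|\leq Ct^{1-s}$, the second term is $O(s^2)$.
\end{proof}

For $s\in[0,\bar s]$, let $\cE_s$ be the class of $L^1_{\rm loc}(\bR^N)$ limits of sets $E_j\in\cS_{s_j}(B_{R_j})$ with $s_j\to s$, $R_j\to\infty$, and $0\in M_j$. By a diagonal argument, $\cE_s$ is compact. It is invariant under dilations and under recentering at points of $M$.

\begin{lemma}\label{lem:cones}
Let $E$ be a limit as in Proposition~\ref{prop:limit}, let $x_0\in M$, and let $r_l\downarrow0$. Then a subsequence of $(E-x_0)/r_l$ converges to a cone in $\cE_s$. Moreover, the link of every cone in $\cE_0$ has volume $\frac12|\bS^{N-1}|$.
\end{lemma}
\begin{proof}
After translating each $E_j$ slightly and rescaling, we may assume that $x_0=0\in M_j$ and $E_j\in\cS_{s_j}(B_{100})$. Let $b_{i,j}$ be the integral in Proposition~\ref{prop:mono} for $E_j$, restricted to $\{2^{-i-1}<|X|\leq2^{-i}\}$. Along a subsequence, $b_{i,j}\to b_i$ for every $i$. Since $\sum b_i\leq C$, we have $b_i\to0$.

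These integrals are scale invariant. Hence we can choose $j_l\to\infty$ so that the sets $F_l=E_{j_l}/r_l$ have the same subsequential limit $F\in\cE_s$ as $E/r_l$, and so that their functions $Z_l$ tend to zero in $L^2_{\rm loc}(\bR^{N+1}_+)$.

Now observe that $\tilde v:=v-s^{-1}t\partial_tv$ is the convolution of $u$ with the probability kernel
\[
\frac{(N+s)c_{N,s}}s\,\frac{t^{2+s}}{(|x|^2+t^2)^{\frac{N+s+2}2}},
\]
which extends continuously in $L^1(\bR^N)$ to $s=0$. Moreover, $X\cdot\nabla\tilde v=(s-t\partial_t)Z$. Passing to the limit in distributions, we see that the function $\tilde v$ of $F$ is homogeneous of degree zero. The same holds for its trace $\one_F-\one_{F^c}$, so $F$ is a cone.

Finally, Lemma~\ref{lem:tail} shows that every set in $\cE_0$ satisfies $|\int_{1<|y|<R}u\,|y|^{-N}dy|\leq C$ for all $R$. For a cone, this integral is $\log R\int_{\bS^{N-1}}u$, so $\int_{\bS^{N-1}}u=0$.
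\end{proof}

We call $x_0\in M$ \textbf{regular} if some tangent cone at $x_0$ is a half-space, and \textbf{singular} otherwise. By Proposition~\ref{prop:eps}, the $M_j$ converge in $C^2$ with multiplicity one near every regular point. The same proposition shows that limits of singular points, along convergent sequences of limit sets, are singular.

\section{Classification of stable links}\label{sec:links}

We use the kernels of~\cite{Tsi} for $N=4$ and $s=0$, namely
\[
B(z)=\int_0^\infty\frac{\rho^2\,d\rho}{(1+\rho^2-2\rho z)^2},\qquad W(z)=\frac12\int_0^\infty\frac{(1-\rho)^2\,d\rho}{(1+\rho^2-2\rho z)^2},\qquad z\in[-1,1).
\]
Both are increasing and convex. The substitution $\rho\mapsto1/\rho$ shows that $B$ is unchanged if the numerator $\rho^2$ is replaced by $1$. Since $\int_0^\infty(\rho-z)(1+\rho^2-2\rho z)^{-2}d\rho=\frac12$, we get $W=(1-z)B-\frac12$. Direct integration gives
\begin{equation}\label{kernels}
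\begin{gathered}
B(\cos\theta)=\frac{\pi-\theta+\sin\theta\cos\theta}{2\sin^3\theta},\qquad(1-z^2)B'-3zB=1,\\
W(\cos\theta)\sin\theta=\frac d{d\theta}\Bigl[\frac{\pi-\theta}2\tan\frac\theta2\Bigr].
\end{gathered}
\end{equation}
On $\bS^3$, the kernels are evaluated at $z=x\cdot y$, and $\mu,\nu$ refer to the link.

\begin{proposition}\label{prop:link}
Let $N\geq4$, and suppose that $C(\Omega)\times\bR^{N-4}\in\cE_0$, where $C(\Omega)$ is the cone over $\Omega\subset\bS^3$. Then, for $|a|\leq1$ and $f=1-a\cdot\nu$,
\begin{equation}\label{link}
\iint B\,(1-\nu_x\cdot\nu_y)\,d\mu\,d\mu\leq\iint W f_xf_y\,d\mu\,d\mu<\infty .
\end{equation}
\end{proposition}
\begin{proof}
\step{Step 1: The limit inequality.}
Every set in $\cE_0$ satisfies, for $\eta\in C_c^\infty(\bR^N)$,
\begin{equation}\label{limitineq}
\iint\frac{\eta_x^2(1-\nu_x\cdot\nu_y)}{|x-y|^N}\,d\mu\,d\mu\leq\frac12\iint\frac{(\eta_x-\eta_y)^2f_xf_y+(\eta_x^2-\eta_y^2)\,a\cdot(\nu_x-\nu_y)}{|x-y|^N}\,d\mu\,d\mu .
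\end{equation}
To see this, let $j\to\infty$ in~\eqref{test1} with $R$ fixed. The left side is lower semicontinuous. On the right, the region $|x-y|<\delta$ contributes $O(\delta^{(1-\bar s)/2})$ uniformly in $j$, by~\eqref{potential}, \eqref{energy}, and the Cauchy--Schwarz inequality. The rest converges by Proposition~\ref{prop:limit}(i). We then let $R\to\infty$. The same bounds show that all integrals converge absolutely.

\step{Step 2: Removing the flat factor.}
Let $m=N-4>0$. We apply~\eqref{limitineq} with $\eta(x)\zeta(w/R)$, where $x\in\bR^4$, $w\in\bR^m$, and $\int\zeta^2=1$, and we divide by $R^m$. Denote by $h$ the difference of the two $w$ variables. Integrating in $w$ and then in $h$ produces a fixed multiple of each term of~\eqref{limitineq} for $C(\Omega)\subset\bR^4$, and one error term. The error is at most
\[
\frac C{R^2}\iint|\eta_x\eta_y|\int_{\bR^m}\frac{|h|^2\,dh}{(|x-y|^2+|h|^2)^{N/2}}\,d\mu\,d\mu=\frac{C'}{R^2}\iint\frac{|\eta_x\eta_y|}{|x-y|^2}\,d\mu\,d\mu ,
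\]
which tends to zero by~\eqref{area}. Hence~\eqref{limitineq} holds for $C(\Omega)$ with $N=4$.

\step{Step 3: The Hardy weight.}
Take $\eta(x)=|x|^{-1}\zeta(\ell^{-1}\log|x|)$ with $\zeta\in C_c^\infty(\bR)$ and $\int\zeta^2=1$. Write the two points as $e^tx$ and $e^t\rho y$ with $x,y\in\bS^3$, and integrate first in $t$.

The left side of~\eqref{limitineq} becomes $\ell\iint B(1-\nu_x\cdot\nu_y)$. The last term on the right vanishes, because $\int_0^\infty(\rho^2-1)|x-\rho y|^{-4}d\rho=0$. For the remaining term, we use $\rho^{-1}\log^2\rho\leq(1-\rho^{-1})^2$ to get
\[
\int_\bR\Bigl[\zeta\Bigl(\frac t\ell\Bigr)-\frac1\rho\,\zeta\Bigl(\frac{t+\log\rho}\ell\Bigr)\Bigr]^2dt\leq\ell(1-\rho^{-1})^2+\frac{C_\zeta\log^2\rho}{\ell\rho}\leq\Bigl(\ell+\frac{C_\zeta}\ell\Bigr)(1-\rho^{-1})^2 .
\]
This term is therefore at most $(\ell+C_\zeta/\ell)\iint Wf_xf_y$. It is finite by~\eqref{area}, since $W\leq C/|x-y|$. We divide by $\ell$ and let $\ell\to\infty$.
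\end{proof}

\subsection{The limit link in four dimensions}
Set
\[
c_0=W(0)=\frac\pi4-\frac12,\qquad W_1=(W-c_0)_+,\qquad\tilde B=B-4W_1 .
\]
Note that $W_1=0$ for $z\leq0$.

\begin{lemma}\label{lem:lines}
Let $b=2-\frac{8\pi}{9\sqrt3}\in(0.38,0.39)$. On $[-1,1)$ we have
\[
\tilde B(z)\geq\frac8{15}+\frac z5\geq\frac13\qquad\text{and}\qquad\tilde B(z)\geq\frac23+bz .
\]
\end{lemma}
\begin{proof}
We have $B(-1)=\frac13$ and $B'(-1)=\frac15$. By~\eqref{kernels}, $B(-\frac12)=\frac{4\pi}{9\sqrt3}-\frac13$ and $B'(-\frac12)=b$. The two lines are thus the tangents to $B$ at $-1$ and at $-\frac12$, and convexity proves the lemma for $z\leq0$.

For $z\geq0$ the second line is the larger one, and $\tilde B=(4z-3)B+\pi$. Write $B=\sum\beta_kz^k$. By~\eqref{kernels}, $\beta_0=\frac\pi4$, $\beta_1=1$, and $(k+1)\beta_{k+1}=(k+2)\beta_{k-1}$. The ratios $r_k=\beta_k/\beta_{k-1}$ satisfy $r_kr_{k+1}=\frac{k+2}{k+1}$, so $r_{k+2}<r_k$. Since $r_1=\frac4\pi$ and $r_2=\frac{3\pi}8$ are below $\frac43$, all the coefficients $4\beta_{k-1}-3\beta_k$ are positive. Hence
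\[
\tilde B-\tfrac23-bz\geq\bigl(\tfrac\pi4-\tfrac23\bigr)+(\pi-3-b)z+\bigl(4-\tfrac{9\pi}8\bigr)z^2\geq0.118-0.25z+0.46z^2>0. \qedhere
\]
\end{proof}

\begin{proposition}\label{prop:classify}
Let $\Omega\subset\bS^3$ be a Caccioppoli set with $|\Omega|=\frac12|\bS^3|$ that satisfies~\eqref{link} for all $|a|\leq1$. Then $\Omega$ is a hemisphere up to a null set.
\end{proposition}
\begin{proof}
Put
\[
L=\mu(\bS^3),\qquad a=\frac1L\int\nu\,d\mu,\qquad\alpha=1-|a|^2,\qquad\lambda=\frac{4\pi}L .
\]
Then $0\leq f\leq2$ and $f=\nu\cdot(\nu-a)$. Consequently,
\begin{equation}\label{moments}
\int f\,d\mu=L\alpha,\qquad\int f^2d\mu\leq\int|\nu-a|^2d\mu=L\alpha,\qquad\iint(1-\nu_x\cdot\nu_y)\,d\mu\,d\mu=L^2\alpha .
\end{equation}

\step{Step 1: Bounds on the kernel $W$.}
Fix $x\in\partial^*\Omega$, and let $e=\nu_x\perp x$ and $\Phi=\min\{W_1,k\}$. The divergence theorem on $\bS^3$ gives
\[
\int\Phi(x\cdot y)\,e\cdot\nu_y\,d\mu_y=-\int_\Omega(e\cdot y)\,\bigl(z\Phi'(z)+3\Phi(z)\bigr)\,dy .
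\]
Since $z\Phi'+3\Phi\geq0$, the right side is largest for the hemisphere $\{e\cdot y<0\}$. Evaluating the left side there and using~\eqref{kernels}, we bound it by
\[
2\pi\int_0^{\pi/2}(W(\cos\theta)-c_0)\sin\theta\,d\theta=2\pi\Bigl(\frac\pi4-c_0\Bigr)=\pi .
\]
Letting $k\to\infty$, we obtain $\int W_1\,d\mu_y\leq\pi+\int W_1(1-\nu_x\cdot\nu_y)\,d\mu_y$. Now $W\leq c_0+W_1$, $2f_xf_y\leq f_x^2+f_y^2$, and $f^2\leq4$. Therefore
\[
\iint Wf_xf_y\leq c_0\Bigl(\int f\Bigr)^2+\pi\int f^2+4\iint W_1(1-\nu_x\cdot\nu_y).
\]
Together with~\eqref{link} and~\eqref{moments}, this yields
\begin{equation}\label{upper}
\frac1{L^2}\iint\tilde B\,(1-\nu_x\cdot\nu_y)\,d\mu\,d\mu\leq c_0\alpha^2+\frac{\lambda\alpha}4 .
\end{equation}

\step{Step 2: Bounds on area and second moments.}
Let $u_k$ be the mean square over $\bS^3$ of the degree $k$ component of $u=\one_\Omega-\one_{\Omega^c}$. Then $u_0=0$ and $\sum u_k=1$.

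Let $x,x'$ be a uniformly random pair of points at distance $\theta$. The expected value of $|u(x)-u(x')|=1-u(x)u(x')$ is at most the expected variation of $u$ along the arc joining them. By Crofton's formula, the latter is $\theta L/(2\pi^2)$. By the Funk--Hecke formula, this means that
\[
1-\sum_{k\geq1}u_k\frac{\sin(k+1)\theta}{(k+1)\sin\theta}\leq\frac{2\theta}{\pi\lambda}.
\]
Averaging against $\frac2\pi\sin^2\theta\,d\theta$ gives $\lambda\leq1$. At $\theta=\frac\pi3$, the coefficient of $u_2$ vanishes and all the others are at most $\frac12$. Hence
\begin{equation}\label{u2}
u_2\leq\frac4{3\lambda}-1 .
\end{equation}

The matrix $\mathsf M=\int x\otimes\nu\,d\mu$ is traceless because $x\perp\nu$, and it is symmetric because rotation fields are divergence free. Let $S$ be symmetric and traceless with $|S|=1$, and put $Y=x\cdot Sx$. Then $\Delta Y=-8Y$, and $Y$ has mean square $\frac1{12}$. Thus
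\[
S:\mathsf M=\frac12\int_\Omega\Delta Y=-2\int_{\bS^3}uY\leq4\pi^2\sqrt{u_2/12},
\]
so $|\mathsf M|^2\leq\frac43\pi^4u_2$. With~\eqref{u2}, we conclude that
\begin{equation}\label{linear}
\frac1{L^2}\iint z\,(1-\nu_x\cdot\nu_y)\,d\mu\,d\mu=\frac{|\int x\,d\mu|^2-|\mathsf M|^2}{L^2}\geq-\mathsf m,\qquad\mathsf m:=\frac{\pi^2}{12}\lambda\Bigl(\frac43-\lambda\Bigr).
\end{equation}

\step{Step 3: Conclusion of the proof.}
Suppose that $\alpha>0$. Inserting $\tilde B\geq\frac13$ in~\eqref{upper} gives
\[
\alpha\geq\alpha_0:=\frac{\frac43-\lambda}{\pi-2}.
\]
Inserting the two lines of Lemma~\ref{lem:lines} and using~\eqref{linear}, we get $F_1(\alpha)\leq0$ and $F_2(\alpha)\leq0$, where
\[
F_1(t)=\frac8{15}t-\frac{\mathsf m}5-c_0t^2-\frac{\lambda t}4,\qquad F_2(t)=\frac23t-b\,\mathsf m-c_0t^2-\frac{\lambda t}4 .
\]
Since $\lambda\leq1$ and $\frac1{\pi-2}>0.87>\frac{\pi^2}{12}$, we have
\[
F_1(\alpha_0)=\frac15\Bigl(\frac43-\lambda\Bigr)\Bigl(\frac1{\pi-2}-\frac{\pi^2}{12}\lambda\Bigr)>0 .
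\]
Using $c_0<0.286$, $\frac{\pi^2}{60}<0.165$, and $\frac{b\pi^2}{12}<0.324$, we also find
\begin{align*}
F_1(\tfrac12)&\geq0.195-0.345\lambda+0.165\lambda^2,\\
F_2(\tfrac12)&\geq0.261-0.557\lambda+0.324\lambda^2,\\
F_2(1)&\geq0.380-0.682\lambda+0.324\lambda^2 .
\end{align*}
The three discriminants are below $-0.009$, $-0.028$, and $-0.027$, respectively, so all three values are positive.

The functions $F_1,F_2$ are concave. Hence $F_1(\alpha)>0$ if $\alpha_0\leq\alpha\leq\frac12$, and $F_2(\alpha)>0$ if $\frac12\leq\alpha\leq1$. This is a contradiction, so $\alpha=0$. Then $\nu=a$ almost everywhere, $\mu$ is supported on the equator $a^\perp$, and $\Omega$ is a hemisphere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compactness}]
The convergence statements follow from Proposition~\ref{prop:limit} and the remarks after Lemma~\ref{lem:cones}.

The class $\cE_0$ is compact, its tangent sets are cones, and limits of singular points are singular. Also, the tangent cones of a cone at a point $y\neq0$ are invariant in the direction $y$. Federer's dimension reduction~\cite[Appendix A]{Sim} therefore applies. If (i) failed, it would produce a singular cone $C(\Omega)\times\bR^{N-4}\in\cE_0$. By Lemma~\ref{lem:cones}, $\Omega$ has half the volume of $\bS^3$. By Propositions~\ref{prop:link} and~\ref{prop:classify}, it is a hemisphere, which is a contradiction.

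For (ii), the equation for $E_j$ says that
\[
\PV\int u_j(y)\bigl(|x-y|^{-N-s_j}-\one_{\{|y|>1\}}|y|^{-N-s_j}\bigr)dy
\]
does not depend on $x\in M_j$. The kernel is $O(|y|^{-N-1})$ at infinity, and the convergence is in $C^2$ near regular points. Hence these integrals converge to the one in (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $N=4$, a sequence with $s_j\downarrow0$ and unbounded curvature in $B_{1/2}$ would contradict Theorem~\ref{thm:compactness}(i). This gives $s_*$ and $C$.

Let $N=3$. If $E\in\cS_s(B_1)$, then $E\times\bR\in\cS_s(B_1\times\bR)$. Indeed, integrating the kernel in the new variable reproduces $K$ up to a constant. By the Cauchy--Schwarz inequality in that variable, the second variation of $E\times\bR$ at $\phi$ is at least a positive multiple of that of $E$ at $\|\phi(x,\cdot)\|_{L^2(\bR)}$. So the estimate holds for $s<s_*$. By the main theorem of~\cite{CDSV}, it also holds with a universal constant for $s\in[\bar s,1)$, for some universal $\bar s<1$.

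It remains to treat sequences with $s_j\to s\in[s_*,\bar s]$. By Lemma~\ref{lem:cones} and Proposition~\ref{prop:eps}, it suffices to show that every cone $F\in\cE_s$ is a half-space.

A tangent cone of $F$ at a boundary point $y\neq0$ has the form $F'\times\bR$, where $F'\subset\bR^2$ is a finite union of sectors. If $F'$ were not a half-plane, two of its boundary rays would have different normals. Each region $\{2^{-i-1}<|x'|<2^{-i}\}$ would then contribute at least a fixed positive amount to the integral in~\eqref{energy}, which is finite. Thus $F$ is regular away from the origin.

The first and second inner variations of the $s$-perimeter in a ball $B$ are integrals of $|\one_E(x)-\one_E(y)|K$ against bounded functions, over $\bR^6\setminus(B^c\times B^c)$. Since $s>0$, they pass to the limit by~\eqref{area}. So $F$ is stationary and stable, and it is smooth away from the origin by~\cite{BFV}. Thompson's theorem~\cite[Theorem 1.1]{Tho} states that such a cone in $\bR^3$ is a half-space.
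\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For (i), Theorem~\ref{thm:main} in $B_R$ gives $|A|\leq C/R$, and we let $R\to\infty$. The surface is then a union of parallel hyperplanes. By Proposition~\ref{prop:limit}, applied to blow-downs, and~\eqref{area}, there are finitely many of them. Two of them with opposite normals would make the integral in~\eqref{energy} at least $cr^3$ for large $r$, with $c>0$ depending on the surface. Hence there is only one.

For (ii), by~\cite[Theorem 3.5 and Corollary 3.6]{Tsi}, every limit as $s\downarrow0$ of links of such cones has half volume and satisfies~\eqref{link}. By Proposition~\ref{prop:classify}, it is a hemisphere. By~\cite[Proposition 4.4]{Tsi}, this implies that the cones are flat for small $s$.

For (iii), minimizing cones in $\bR^3$ are flat~\cite{Tsi,Tho}. Hence those in $\bR^4$ have smooth links~\cite{CRS,BFV}, and they are flat by (ii). Minimizers are therefore smooth and stable, and Theorem~\ref{thm:main} applies.
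\end{proof}

\appendix
\section{Estimates for flat graphs}

For fixed $s$, the smoothness of Lipschitz graphs is known~\cite{BFV,FV}. We prove a uniform estimate for small slopes, using the symmetrization of~\cite{BFV}.

\begin{lemma}\label{lem:schauder}
There is an $\ve=\ve(N,\bar s)>0$ with the following property. Suppose that $E\in\cS_s(B_1'\times(-1,1))$ coincides in this cylinder with $\{x_N<\varphi(x')\}$, where $|\varphi|\leq\frac12$ and $|\nabla\varphi|\leq\ve$. Then $\|\varphi\|_{C^{2,1/2}(B'_{1/2})}\leq C$.
\end{lemma}
\begin{proof}
Let $n=N-1$, $\vartheta=\frac{1+s}2$, and $\gamma=\frac{1-s}2$, so that $(1+s)+\gamma=1+\vartheta$. We drop the primes from points and balls of $\bR^n$.

\step{Step 1: Choice of scale.}
For $x\in B_{3/4}$, put $d(x)=\frac34-|x|$. Let $r(x)$ be the largest $r\leq d(x)/2$ with $r^{1+\vartheta}[D^2\varphi]_{\vartheta,B_r(x)}\leq\ve$. Since $\varphi$ is smooth, $L=\sup d/r$ is finite. By interpolation, it suffices to bound $L$, so assume that $L$ is large.

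Choose $x_0$ with $d(x_0)/r(x_0)\geq L/2$. Then $r(x)\geq r(x_0)/4$ on $B_{d(x_0)/2}(x_0)$. We translate $(x_0,\varphi(x_0))$ to the origin, rescale by $r(x_0)$, and put $\Lambda=L/20$. By interpolation, the new function satisfies
\begin{equation}\label{norms}
\|\nabla\varphi\|_{C^{1,\vartheta}(B_{4\Lambda})}\leq C\ve,\qquad[D^2\varphi]_{\vartheta,B_1}=\ve ,
\end{equation}
and it describes $E$ in $B_{4\Lambda}\times(-4\Lambda,4\Lambda)$.

\step{Step 2: The differentiated equation.}
Let $w=\partial_i\varphi$, and set
\[
q_h=\frac{\varphi(x+h)-\varphi(x)}{|h|},\qquad G(q)=(1+q^2)^{-\frac{N+s}2}-1 .
\]
Fix a smooth function $\chi_0$ with $\chi_0=1$ on $[0,1]$ and $\chi_0=0$ on $[2,\infty)$, and cut off the kernel by $\chi(z)=\chi_0(|z'|/\Lambda)\chi_0(|z_N|/\Lambda)$. We differentiate the equation along the tangent vector $T=e_i+w(x)e_N$. As in~\eqref{stab}, this gives, for $x\in B_\Lambda$,
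\begin{equation}\label{weq}
\PV\int_{\bR^n}\chi_0(|h|/\Lambda)\,(1+G(q_h))\,\frac{w(x+h)-w(x)}{|h|^{n+1+s}}\,dh=\tau\cdot T .
\end{equation}
Here $\tau$ is the convolution of $\one_E$ with $\pm\nabla[(1-\chi)K]$, evaluated on the graph. Hence $\|\tau\cdot T\|_{C^\gamma}\leq C/\Lambda$.

Symmetrizing in $h$, we write the term containing $G$ as $\frac12\int\chi_0\,I(x,h)|h|^{-n-1-s}dh$, where
\[
I=G(q_h)\bigl[w(x+h)+w(x-h)-2w(x)\bigr]+\bigl[G(q_{-h})-G(q_h)\bigr]\bigl[w(x-h)-w(x)\bigr].
\]
The function $G$ is even and vanishes to second order at $0$. By~\eqref{norms}, $|q_h|+|\nabla_xq_h|\leq C\ve$ and $|q_h+q_{-h}|\leq C\ve\min\{1,|h|\}$. Therefore
\[
|I|\leq C\ve^3\min\{1,|h|^{1+\vartheta}\},\qquad|\nabla_xI|\leq C\ve^3\min\{1,|h|^\vartheta\}.
\]
To compare two points at distance $\ell\leq1$, we use the first bound for $|h|<\ell$ and the second for $|h|>\ell$. Each region contributes at most $C\ve^3\ell^\gamma$. So this term has $C^\gamma(B_\Lambda)$ norm at most $C\ve^3$.

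\step{Step 3: Conclusion.}
Let $\bar w=w\one_{B_{4\Lambda}}$. Removing the cutoff from the linear part of~\eqref{weq} costs at most $C\ve/\Lambda$ in $C^\gamma(B_\Lambda)$. Thus
\[
\bigl\|(-\Delta)^{\frac{1+s}2}\bar w\bigr\|_{C^\gamma(B_\Lambda)}\leq C(\ve^3+\Lambda^{-1}).
\]
The interior Schauder estimate for the fractional Laplacian~\cite{Sil,RS} states that
\[
[\nabla\bar w]_{\vartheta,B_{\Lambda/2}}\leq C\Bigl(\Lambda^{-1-\vartheta}\|\bar w\|_{L^\infty(\bR^n)}+\bigl\|(-\Delta)^{\frac{1+s}2}\bar w\bigr\|_{C^\gamma(B_\Lambda)}\Bigr).
\]
Its constant is uniform for $s\in[0,\bar s]$, because $\frac{1+s}2$, $\gamma$, and $\vartheta$ stay in a compact subset of $(0,1)$. With~\eqref{norms}, we obtain $\ve\leq C\ve^3+C/\Lambda$. For $\ve$ small, this bounds $\Lambda$.
\end{proof}

\end{document}
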